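# Super-rigidity of $J$-holomorphic curves with immersed Lagrangian boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a generic domain-independent almost complex structure in dimension at least six, every simple holomorphic curve of index zero with boundary and corners on a Lagrangian immersion is super-rigid. This is the bordered form of the super-rigidity conjecture, which Wendl settled for closed curves. We also show that one generic structure makes every curve a cover of a simple one for all real analytic Lagrangians at once, which answers a question of Perrier. We deduce finiteness theorems for bordered curves in Calabi–Yau threefolds.

## 1. Introduction

### 1.1. Setting

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n\ge4$, and let $\mathcal J$ be the space of compatible almost complex structures with the $C^\infty$ topology. Classical transversality applies only to simple curves. Kwon–Oh [KO00] and Lazzarini [Laz00, Laz11] showed how to cut a disk with Lagrangian boundary into covers of simple ones, and Perrier [Per18] extended this to Lagrangian immersions. In applications the covers are then avoided by an index count, under an assumption such as monotonicity.

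Without such an assumption the covers cannot be avoided, and they are usually not regular. The best one can hope for is that a cover of a rigid curve has no deformations except those of the covering map. For closed curves this is the super-rigidity conjecture of Bryan–Pandharipande [BP01]. Wendl [Wen23] proved it, after work of Taubes [Tau96], Eftekhary [Eft16] and Gerig–Wendl [GW17]; see also [DW23]. The bordered statement is the geometric picture behind the multiple cover formulas of open Gromov–Witten theory [OV00, KL01]. We know of no earlier proof of it, even for disks on an embedded Lagrangian.

### 1.2. Main theorem

Fix a Lagrangian immersion $i:L\looparrowright M$ of a closed manifold, with transverse double points and no triple points. Following [Per18], we call such an immersion *generic*.

A *curve* is a non-constant $J$-holomorphic map $u:(S,\partial S)\to(M,i(L))$ of finite energy. Here $S$ is a compact connected Riemann surface, possibly without boundary. The restriction to $\partial S$ lifts to $L$ except at finitely many *corners*, where it changes branch at a double point. A curve is *simple* if its injective points are dense. Its *index* is the expected dimension of its moduli space, and it is *regular* if that space is cut out transversally at $u$. Without corners, $\operatorname{ind}u=(n-3)\chi(S)+\mu(u)$.

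At a corner, $u(z)$ is asymptotic to $az^{\alpha/\pi+m}$, where $m\ge0$ is an integer and $\alpha$ is a Kähler angle of the ordered pair of branches ([RS01], [Per18, Proposition 4]). We call $u$ *immersed* if $du\neq0$ away from the corners and this exponent is the smallest possible at each corner.

An immersed curve has a normal bundle $N$ of complex rank $r=n-1$, with a totally real subbundle $N_{\mathbb R}$ along the boundary. The linearized equation induces a real linear Cauchy–Riemann operator $D^N$. It acts on sections with boundary values in $N_{\mathbb R}$ which decay on the strip-like ends at the corners. Its index is $\operatorname{ind}u$, and it is onto exactly when $u$ is regular.

**Definition 1.** A *cover* is a non-constant holomorphic map $\varphi:S'\to S$ with $\varphi^{-1}(\partial S)=\partial S'$. Its branch points lie in the interior. A simple curve of index zero is *super-rigid* if it is immersed and $\ker\varphi^*D^N=0$ for every cover $\varphi$.

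**Theorem 1.** *For $J$ in a residual subset of $\mathcal J$, the following hold for curves of every topological type.*

1. *Every curve is a cover of a simple curve, and every simple curve is regular.*
2. *Every unbranched cover of a simple immersed curve is regular.*
3. *If $n\ge3$, every simple curve of index zero is super-rigid.*

For disks, (1) is due to Lazzarini and Perrier when $n\ge3$, and to Zehmisch [Zeh15] when $n=2$ and $L$ is embedded. Their residual sets depend on $L$. Perrier asks whether this dependence can be removed [Per18, Remark 4]. We prove that it can for real analytic boundary conditions.

**Theorem 2.** *Fix a real analytic structure on $M$. There is a residual subset of $\mathcal J$ such that, for every $J$ in it and every real analytic generic Lagrangian immersion, every curve is a cover of a simple curve. Any given countable family of smooth generic immersions may be included as well.*

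No $J$ works for all smooth Lagrangians; see Remark 1.

### 1.3. Applications

Call $J_0$ *symmetric* if some neighborhood of an embedded $L$ carries an antiholomorphic involution with fixed set $L$. Every $L$ has such structures, by Weinstein's theorem. A structure which is integrable near $L$, with $L$ real analytic, is symmetric.

**Theorem 3.** *Let $n=3$, and let $L$ be embedded, with Maslov class vanishing on $H_2(M,L)$.*

1. *For generic $J\in\mathcal J$, the simple curves are embedded, pairwise disjoint and super-rigid. For each $E$, only finitely many have area at most $E$ and $\chi(S)\ge-E$.*
2. *Let $J_0$ be symmetric and let $W$ be a small closed tubular neighborhood of $L$. For generic $J$ equal to $J_0$ on $W$, the conclusions of (1) hold, and only finitely many simple curves have area at most $E$, whatever their topology. For given $E$, this finiteness persists on a neighborhood of $J$ in $\mathcal J$.*

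The model for (2) is the theorem of Doan–Walpuski [DW21] on closed curves.

### 1.4. Outline of the proof of the Main Theorem

A curve which does not factor maps an interior arc into $L$. We exclude this by a local argument with no Fredholm theory: after a small perturbation of $J$ of high frequency, every holomorphic disk oscillates too much to follow $L$. The idea resembles the classical Baire proof that a generic smooth function is nowhere analytic.

For covers we use the strategy of Taubes and Wendl. The operator $\varphi^*D^N$ splits into operators twisted by irreducible local systems, and we bound the codimension of the set where one of them has a kernel. The difficulty is that a perturbation of $J$ acts in the same way on all sheets of the cover. Wendl overcomes it by showing that *Petri's condition* fails only in infinite codimension. We prove the form of this fact that we need from the singularity of the Green's function. The proof is short and does not involve the boundary or the corners.

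### 1.5. Outline of the paper

Section 2 proves Theorem 2, and Section 3 proves Theorem 1. In Section 4 we show that a super-rigid curve is isolated among curves of arbitrary topology, and we deduce Theorem 3.

## 2. The frame of a curve for a generic structure

### 2.1. Holomorphic disks do not contain Lagrangian arcs

**Definition 2.** A class $\mathcal L$ of Lagrangian submanifolds, not necessarily closed, is *small* if there are countably many closed Darboux balls $B_j$ and compact sets $\mathcal K_j\subset C^\infty(B_j,\mathbb R^n)$ with the following property. Near each of its points, each member of $\mathcal L$ is the regular zero set of some $f\in\mathcal K_j$, the point being interior to $B_j$.

The local branches of one immersion form a small class, and countable unions of small classes are small. By the Cauchy estimates, the class of all real analytic Lagrangian submanifolds is small.

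**Proposition 1.** *Let $\mathcal L$ be small. For $J$ in a residual subset of $\mathcal J$, no non-constant $J$-holomorphic disk maps an interior $C^1$ arc into a member of $\mathcal L$.*

*Proof.* We work in one ball $B=B_j\subset\mathbb R^{2n}$, with $\mathcal K=\mathcal K_j$, and write $z=s+it$.

**Step 1: reduction to closed sets.** Consider triples $q=(I,\tau,F)$, where $I$ is a compatible complex structure on $\mathbb R^{2n}$, $F:\mathbb R^{2n}\to\mathbb R^n$ is a linear surjection with Lagrangian kernel, and $0\ne\tau\in\ker F$. Then $F(I\tau)\ne0$. For $H\in\mathfrak{sp}(2n,\mathbb R)$ and a covector $\xi$ with $\xi(\tau)\ne0$, put
$$X(I,\tau)=\big(\xi(I\tau)-\xi(\tau)I\big)^{-1}[H,I]\tau .$$
Say that $(H,\xi)$ *detects* $q$ if $\xi(\tau)\neq0$ and $F(X(I,\tau))\notin\mathbb R\,F(I\tau)$. As $H$ varies, $[H,I]\tau$ takes every value. Since $n\ge2$, every triple is detected by some pair. Detection is an open condition, so the space of triples is a countable union of compact sets $Q$, each detected by a single pair.

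Fix such a $Q$ and an integer $k$. Let $\mathcal C$ be the set of $J$ for which there are $f\in\mathcal K$ and a $J$-holomorphic map $u$ from the unit disk to $B$ such that

- $|du|\le k$, and $u$ stays at distance at least $1/k$ from $\partial B$;
- $(J_{u(0)},\partial_su(0),df_{u(0)})\in Q$;
- $f\circ u$ vanishes on a compact connected set joining $0$ to the circle $|z|=\frac12$.

By elliptic regularity and the Arzelà–Ascoli theorem, $\mathcal C$ is closed. If $J$ violates the proposition, choose a point of the arc where $du\neq0$, and rescale and rotate the domain about it. This shows that $J$ lies in one of the countably many sets $\mathcal C$. It remains to prove that $\mathcal C$ has empty interior.

**Step 2: the perturbation.** Suppose that $\mathcal C$ contains a neighborhood of $J_0$. Then it contains a $C^{m-1}$-neighborhood for some $m\ge2$. Let $(H,\xi)$ detect $Q$. Let $\rho$ be a cutoff function supported in the interior of $B$ and equal to $1$ at distance at least $1/k$ from $\partial B$. Put
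$$J_\lambda=e^{a}J_0e^{-a},\qquad a=\lambda^{-m}\rho\,\cos(\lambda\xi)\,H .$$
For large $\lambda$ we have $J_\lambda\in\mathcal C$, with witnesses $f=f_\lambda$ and $u=u_\lambda$. Along a sequence $\lambda\to\infty$, their triples converge to some $(I,\tau,F)\in Q$.

All bounds below are uniform in $\lambda$, on fixed small disks about $0$. Since $\|J_\lambda\|_{C^{j+1/2}}\lesssim1+\lambda^{j+1/2-m}$, the Schauder estimates give
$$\|u\|_{C^{j+3/2}}\lesssim1+\lambda^{j+1/2-m}.\tag{1}$$
In particular $u$ is bounded in $C^{5/2}$.

**Step 3: removing the oscillation.** Put $\psi=\xi\circ u$ and $X_\lambda=X(J_0(u),\partial_su)$, and define
$$\tilde u=u-\lambda^{-m-1}X_\lambda\sin(\lambda\psi).$$
The equation of $u$ reads
$$\partial_tu-J_0(u)\partial_su=\lambda^{-m}\cos(\lambda\psi)\,[H,J_0(u)]\,\partial_su+O(\lambda^{-2m}).$$
By definition, $(\partial_t\psi-\partial_s\psi\,J_0(u))X_\lambda=[H,J_0(u)]\partial_su$. So the terms of order $\lambda^{-m}$ cancel in
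$$g=\partial_t\tilde u-J_0(\tilde u)\partial_s\tilde u .$$
Thus $g$ is $\lambda^{-m-1}$ times a smooth function of $u$, $du$, $d^2u$, $e^{i\lambda\psi}$ and $\lambda^{-1}$. By (1), $\|g\|_{C^{m+1/2}}\lesssim\lambda^{-1/2}$. As $\tilde u$ is bounded in $C^{3/2}$, elliptic regularity shows that it is bounded in $C^{m+3/2}$.

**Step 4: restriction to the arc.** Choose linear forms $\ell_1,\ell_2$ on $\mathbb R^n$ with
$$\ell_1F(I\tau)\ne0,\qquad\ell_2F(I\tau)=0,\qquad\ell_2F(X(I,\tau))=1 .$$
Near $0$, the zero set of $\ell_1f(\tilde u)$ is a graph $t=\gamma(s)$, with $\gamma$ bounded in $C^{m+3/2}$. The zero set of $\ell_1f(u)$ is a graph $t=\gamma(s)+O(\lambda^{-m-1})$, tangent to the real axis at $0$. By the third condition defining $\mathcal C$, all of $f(u)$ vanishes on this second graph over an interval of fixed length with endpoint $0$.

The function $h(s)=\ell_2f(\tilde u(s,\gamma(s)))$ is bounded in $C^{m+3/2}$. Expand the equation $\ell_2f(u)=0$ on the second graph at $s=\sigma/\lambda$. The gap between the two graphs contributes $o(\lambda^{-m-1})$, because $\ell_2F(I\tau)=0$. We get
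$$\lambda^{m+1}h(\sigma/\lambda)+\sin\big(\lambda\psi(0)+\xi(\tau)\sigma\big)\longrightarrow0,$$
locally uniformly for $\sigma$ in a half-line. The first term differs from a polynomial of degree $m+1$ by $O(\lambda^{-1/2})$. After passing to a subsequence, a non-constant sine function is therefore a limit of polynomials of bounded degree. This is impossible. ∎

### 2.2. Proof of Theorem 2

Lazzarini associates to a curve $u$ its *frame* $\mathcal W(u)\subset S$, a closed set with $\partial S\subset\mathcal W(u)\subset u^{-1}(i(L))$. We use two facts, valid for every $J$ and every generic immersion.

- Each point of $\mathcal W(u)$ in the interior of $S$ lies on a $C^1$ arc contained in $\mathcal W(u)$ [Per18, Proposition 11].
- If $\mathcal W(u)=\partial S$, then $u$ is a cover of a simple curve [Per18, Corollary 3].

Apply Proposition 1 to the class of all real analytic Lagrangians, together with the branches of the given countable family. It excludes interior arcs of the frame, so $\mathcal W(u)=\partial S$. ∎

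**Remark 1.** For $J$ as in Theorem 2, every polygon whose sides lie on distinct real analytic Lagrangians in general position is simple, since a cover of degree at least two would repeat a corner.

Some restriction on the Lagrangians is necessary. Given any $J$, take an embedded $J$-holomorphic disk and draw in it an immersed polygon, with embedded sides, which partly overlaps itself. Its sides extend to closed smooth Lagrangians in general position. This polygon is neither simple nor multiply covered.

## 3. The normal operator of a multiple cover

### 3.1. Simple curves

For Theorem 3 we also need a relative statement. Fix an open set $U\subset M$ and $J_0\in\mathcal J$, and let $\mathcal J_U$ consist of the structures equal to $J_0$ outside $U$. We assume that either $U=M$ or $L$ is embedded. In the first case we discard the closed nowhere dense set of $J$ having a repeated Kähler angle at some double point.

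We use the standard transversality theory ([MS12, Chapter 3], [Per18, Section 3.1], [Zeh15]). For generic $J\in\mathcal J_U$, every simple curve with an injective point in $U$ is regular, and it is immersed if its index is zero. Indeed, a critical point has codimension $2n-2$ in the interior and $n-1$ on the boundary. Curves with a non-minimal corner are cut out in a Sobolev space whose weight lies between the two smallest exponents, where the index is lower by one.

Being immersed is an open condition. By the exponential estimates of [RS01], the operator $D^N$ of an immersed curve varies continuously with the curve and with $J$. It is differentiable under variations of $J$ supported away from the double points.

### 3.2. Twisted operators

Let $v:S\to M$ be simple and immersed. A *twisting* consists of distinct interior points $b_1,\dots,b_s$ and a flat Euclidean bundle $V$ on their complement. We require the monodromy group $G$ to be finite and to act irreducibly on the fiber $V_0$. We also require the monodromy $g_j$ around each $b_j$ to be non-trivial. The case $s=0$ is allowed.

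Let $\varphi:\tilde S\to S$ be the associated Galois cover. The *twisted operator* $D_V$ is $\varphi^*D^N\otimes\mathrm{id}$, acting on $G$-equivariant sections of $\varphi^*N\otimes_{\mathbb R}V_0$. It is Fredholm. Away from the $b_j$ it is just $D^N$ acting on each component of a section of $N\otimes V$ in a flat frame.

**Lemma 1.** *If $\ker\varphi^*D^N\neq0$ for some cover, then $\ker D_V\neq0$ for some twisting. If $\operatorname{coker}\varphi^*D^N\ne0$ for some unbranched cover, then $\operatorname{coker}D_V\neq0$ for some twisting with $s=0$.*

*Proof.* Pull back to the Galois closure of $\varphi$. The kernel is then a non-zero representation of the deck group, and it contains an irreducible one, $V_0\cong V_0^*$. The inclusion is a non-zero equivariant solution with values in the pullback of $N\otimes V_0$. It descends to the cover defined by the monodromy of $V_0$, because isolated singularities of bounded solutions are removable. For the second statement, apply the same argument to the adjoint operator. ∎

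**Lemma 2.** *We have*
$$\operatorname{ind}D_V=\operatorname{rank}V\cdot\operatorname{ind}v-r\sum_{j=1}^s\operatorname{codim}V_0^{g_j}.$$

*Proof.* After a compact perturbation, $D^N$ is the standard $\bar\partial$ near each $b_j$. The equivariant holomorphic germs with values in $V_0\otimes\mathbb C$ are generated by the $z^{\theta}e$, where $e$ runs over eigenvectors of the monodromy with eigenvalues $e^{2\pi i\theta}$ and $0\le\theta<1$. They define an extension $\mathcal V$ of $V\otimes\mathbb C$ over $b_j$. The kernel and cokernel of $D_V$ are those of the induced operator on $N\otimes\mathcal V$, with boundary condition $N_{\mathbb R}\otimes V$.

The flat unit section of $(\det V)^{\otimes2}$ is real along $\partial S$ and has a pole of order $2\sum\theta$ at $b_j$. Non-real eigenvalues come in conjugate pairs, and $-1$ has $\theta=\frac12$. Hence $2\sum\theta=\operatorname{codim}V_0^{g_j}$, and the Maslov index of $(\mathcal V,V)$ is $-\sum_j\operatorname{codim}V_0^{g_j}$. Since $V$ is trivial on the strip-like ends, the corner terms in the Riemann–Roch formula are multiplied by $\operatorname{rank}V$. The formula follows. ∎

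### 3.3. Varying the operator

Call a small disk $\Delta\subset\operatorname{Int}S$ *admissible* if it misses the $b_j$ and consists of injective points mapped into $U\setminus i(L)$. Over $\Delta$ we trivialize $N$ and write $D^N=D=\bar\partial+C(x)$, with $C(x)\in\operatorname{End}_{\mathbb R}(\mathbb C^r)$.

Let $Y$ be a variation of $J$ which vanishes along $v$. It keeps $v$ holomorphic, and it changes $D^N$ by the normal part of $\zeta\mapsto\frac12(\nabla_\zeta Y)\circ dv\circ j$. Compatibility with $\omega$ puts no constraint on the block of $Y$ which sends tangent vectors to normal vectors. Hence:

> $(*)$ Every $A\in C_c^\infty(\Delta,\operatorname{End}_{\mathbb R}(\mathbb C^r))$ is the variation of $D^N$ induced by some $Y$ which vanishes along $v$ and is supported in $U\setminus i(L)$.

Let $\sigma\in\ker D_V$, and let $t$ be a linear functional vanishing on the image of $D_V$. In a flat orthonormal frame of $V|_\Delta$, the components $\sigma_\alpha$ solve $D\sigma_\alpha=0$. The components $t_\alpha(y)$ are real linear forms on $\mathbb C^r$ which solve the adjoint equation
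$$t_\alpha\circ D:=-\tfrac12\big(\partial_1t_\alpha+(\partial_2t_\alpha)\circ i\big)+t_\alpha\circ C=0 .$$
Put
$$B(x,y)=\sum_\alpha\sigma_\alpha(x)\,t_\alpha(y)\in\operatorname{End}_{\mathbb R}(\mathbb C^r).$$
Then
$$t(A\sigma)=\int_\Delta\operatorname{tr}\big(A(x)B(x,x)\big).\tag{2}$$

If $\sigma\ne0$, the $\sigma_\alpha$ are linearly independent over $\mathbb R$. Indeed, by unique continuation the linear relations among them form a proper $G$-invariant subspace of $V_0^*$. Similarly, if $t\neq0$ then some $t_\alpha$ is non-zero on $\Delta$.

By (2), the obstruction to transversality is that $B$ may vanish on the diagonal. The next lemma says that this imposes infinitely many conditions.

**Lemma 3.** *Suppose that $\sigma\neq0$, $t\ne0$ and $B(x,x)=0$ on $\Delta$. Suppose that $\dot\sigma_\alpha$ and $\dot t_\alpha$ depend linearly on $A$, have $L^1$ norms $O(\sup|A|)$, and satisfy*
$$D\dot\sigma_\alpha=-A\sigma_\alpha,\qquad\dot t_\alpha\circ D=-t_\alpha\circ A\qquad\text{on }\Delta .$$
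*Then the linear map which sends $A$ to the function*
$$\dot B(x)=\sum_\alpha\big(\dot\sigma_\alpha(x)t_\alpha(x)+\sigma_\alpha(x)\dot t_\alpha(x)\big)$$
*has infinite rank.*

*Proof.* **Step 1: the leading term of $B$.** By strong unique continuation, at every point the Taylor series of the $\sigma_\alpha$ are linearly independent, and those of the $t_\alpha$ are not all zero. So $B$ vanishes to finite order at each point of the diagonal. Let $\ell\ge1$ be the least such order, attained at $(0,0)$. All derivatives of $B$ of order less than $\ell$ vanish along the diagonal. Therefore
$$B(x,y)=P(x-y)+O\big(|x-y|^\ell(|x|+|y|)\big),$$
where $P\neq0$ is a homogeneous polynomial of degree $\ell$.

The lowest order terms of the equations in $x$ and in $y$ are
$$\partial_1P+i\,\partial_2P=0,\qquad\partial_1P+(\partial_2P)\circ i=0 .$$
The first gives $P(h)=h^\ell P_0$. Together they show that $\partial_1P=\ell h^{\ell-1}P_0$ commutes with $i$. So $P_0$ is complex linear.

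**Step 2: the Green's function.** Shrink $\Delta$ about $0$, so that $D$ is invertible with a Riemann–Hilbert boundary condition of index zero. Its Green's function satisfies
$$\Gamma(x,y)=\frac1{\pi(x-y)}+O\big(1+\big|\log|x-y|\big|\big).$$
Up to solutions of the homogeneous equations, $\dot\sigma_\alpha(x)$ equals $-\int\Gamma(x,y)A(y)\sigma_\alpha(y)\,dy$, and $\dot t_\alpha(x)$ equals $-\int t_\alpha(y)A(y)\Gamma(y,x)\,dy$. Hence
$$\dot B(x)=-\int\Big(\Gamma(x,y)A(y)B(y,x)+B(x,y)A(y)\Gamma(y,x)\Big)dy+R(x).$$
By interior estimates, every derivative of $R$ near $0$ is $O(\sup|A|)$.

**Step 3: rescaling.** Let $A_0$ be complex conjugation on $\mathbb C^r$, and let $f$ be a real test function on the unit disk. Take $A(y)=f(y/\varepsilon)A_0$ and $x=\varepsilon\zeta$, with $|\zeta|<1$. Modulo polynomials in $\zeta$ of degree at most $\ell+1$, we have $R(\varepsilon\zeta)=O(\varepsilon^{\ell+2})$. So, modulo these polynomials,
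$$\varepsilon^{-\ell-1}\dot B(\varepsilon\zeta)\longrightarrow-\frac1\pi(K*f)(\zeta),\qquad K(h)=(-1)^\ell\,\frac{\bar h^\ell}{h}\,A_0P_0-\frac{h^\ell}{\bar h}\,P_0A_0 .$$

The kernel $K$ is homogeneous of degree $\ell-1$. Its angular Fourier modes are $\pm(\ell+1)$, and they are non-zero because $P_0\ne0$. So $K$ is not a polynomial, and it is singular exactly at $0$. Its translates are therefore linearly independent modulo polynomials. They are $L^1$ limits of functions $K*f$.

For any $c$ we can thus choose $f_1,\dots,f_c$ with the $K*f_j$ independent modulo polynomials of degree at most $\ell+1$. For small $\varepsilon$, the corresponding functions $\dot B$ are independent. ∎

### 3.4. Proof of the Main Theorem

We use Sard's theorem in the following elementary form, in an affine chart of $\mathcal J_U$.

**Lemma 4.** *Let $\Phi(J,y)\in\mathbb R^c$ be continuous near $(J_0,y_0)\in\mathcal J_U\times\mathbb R^a$, with $c>a$. Suppose that $\Phi$ has continuous derivatives in $y$ and along $c$ variations $Y_1,\dots,Y_c$ of $J$. Suppose also that the derivatives along the $Y_j$ are independent at $(J_0,y_0)$. Then the zero set of $\Phi$ near $(J_0,y_0)$ has nowhere dense projection to $\mathcal J_U$.*

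*Proof.* For each $J$ near $J_0$, the equation $\Phi(J+\sum\tau_jY_j,y)=0$ determines $\tau\in\mathbb R^c$ as a $C^1$ function of $y$. Its image has measure zero, so the projection has empty interior. The projection is closed if $y$ is restricted to a compact ball. ∎

**Proposition 2.** *For generic $J\in\mathcal J_U$ the following holds. Let $v$ be a simple immersed curve with an injective point in $U$, and let $V$ be a twisting with $s$ branch points. If*
$$|\operatorname{ind}D_V|\ge\operatorname{ind}v+2s,$$
*then $D_V$ is injective or surjective.*

*Proof.* By Section 3.1 we may restrict to regular $v$. There are countably many topological types of pairs $(v,V)$, and we fix one. The space of triples $p=(J,v,V)$ is second countable. It is locally parametrized by $(J,y)$, where $y\in\mathbb R^a$ records the deformations of $v$ and the branch points, and $a=\operatorname{ind}v+2s$. After local trivializations, the twisted operators form a family $D_p$ with the regularity required in Lemma 4.

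Fix $k,c\ge1$ with $k-c=\operatorname{ind}D_V$. Then
$$\max(k,c)\ge1+|\operatorname{ind}D_V|>a .$$
Let $\mathcal P$ be the set of $p$ with $\dim\ker D_p=k$. We must show that the projection of $\mathcal P$ is meager, and it suffices to do so locally. Call $p\in\mathcal P$ *exceptional* if, for every admissible disk, some pair $\sigma\ne0$, $t\neq0$ has $B(x,x)=0$ on that disk.

**First case: $p_0$ is not exceptional.** Lyapunov–Schmidt reduction gives a map
$$\kappa(p)\in\operatorname{Hom}(\ker D_{p_0},\operatorname{coker}D_{p_0})$$
whose zero set near $p_0$ is $\mathcal P$. Its derivative along a variation $A$ is $\sigma\mapsto[A\sigma]$. Choose an admissible disk on which no pair has $B(x,x)\equiv0$. By (2), for each $\sigma\neq0$ the map $A\mapsto[A\sigma]$ is onto the cokernel. For each $t\neq0$, the map $A\mapsto t\circ A$ is onto the dual of the kernel.

Take $\Phi=\kappa\sigma$ if $c\ge k$, and $\Phi=t\circ\kappa$ otherwise. By $(*)$ and Lemma 4, a neighborhood of $p_0$ in $\mathcal P$ has nowhere dense projection.

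**Second case: $p_0$ is exceptional.** Fix an admissible disk $\Delta$ which remains admissible near $p_0$. By unique continuation, there is a complement $C_0$ to the image of $D_{p_0}$ consisting of sections supported away from $\Delta$. Likewise there is a space $K_0$ of functionals supported away from $\Delta$ which restricts isomorphically to $(\ker D_{p_0})^*$. Near $p_0$, the spaces
$$\{\sigma:D_p\sigma\in C_0\},\qquad\{t:t\circ D_p\in K_0\}$$
form vector bundles of ranks $k$ and $c$. They contain the kernel of $D_p$ and the annihilator of its image, and at $p_0$ they are equal to these spaces.

Consider the bundle of pairs $(\sigma,t)$ of unit vectors, and the function
$$\Psi(p,\sigma,t)=\big(x\mapsto B(x,x)\big)\quad\text{on }\Delta .$$
Every exceptional point near $p_0$ lifts to a zero of $\Psi$.

At a zero over $p_0$, differentiate local sections $\sigma_p$ and $t_p$ along a variation $A$ given by $(*)$. Since $C_0$ and $K_0$ vanish on $\Delta$, the derivatives satisfy the hypotheses of Lemma 3. So $d\Psi$ has infinite rank along these variations. Evaluating finitely many entries of $\Psi$ at finitely many points, we obtain a map $\Phi$ as in Lemma 4, with parameters $(y,\sigma,t)$ and with a target of arbitrarily large dimension.

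The fiber over $p_0$ is compact, so finitely many such neighborhoods cover the zeros of $\Psi$ near it. Hence the exceptional points near $p_0$ have nowhere dense projection. The two cases together cover $\mathcal P$. ∎

*Proof of Theorem 1.* Take $U=M$. Part (1) follows from Theorem 2 and Section 3.1.

For (2), let $s=0$. Lemma 2 gives $\operatorname{ind}D_V\ge\operatorname{ind}v\ge0$. By Proposition 2, $D_V$ is onto, and Lemma 1 applies.

For (3), a simple curve of index zero is immersed by Section 3.1. Since $r=n-1\ge2$, Lemma 2 gives $\operatorname{ind}D_V\le-2s$ for every twisting. By Proposition 2, $D_V$ is injective, and Lemma 1 shows that the curve is super-rigid. ∎

**Remark 2.** For embedded $L$, the same proof gives (3) for generic $J\in\mathcal J_U$ and for all curves with an injective point in $U$.

## 4. Consequences of the main theorem

From now on $L$ is embedded. We use the following consequence of the Federer–Fleming compactness theorem, monotonicity, and the regularity theorem of De Lellis–Spadaro–Spolaor [DSS]; see [DW21].

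> **(R)** In an almost complex manifold, consider a sequence of integral $2$-cycles of locally bounded mass, whose oriented tangent planes tend uniformly to complex lines. Then a subsequence of their supports converges, locally in the Hausdorff sense, to the image of a proper $J$-holomorphic map from a Riemann surface.

This theorem says nothing at boundary points.

### 4.1. Super-rigid curves are isolated

**Proposition 3.** *Let $C$ be an embedded super-rigid $J$-holomorphic curve with $C\cap L=\partial C$, and let $J_k\to J$. Let $u_k$ be $J_k$-holomorphic curves of bounded area and arbitrary topology, whose images converge to $C$ in the Hausdorff sense. Then, for large $k$, $u_k$ is a cover of the $J_k$-holomorphic deformation of $C$.*

For closed curves, the rescaling argument below comes from [Tau96], [Wen23, Appendix B] and [DW21]. The new points are the two barriers and the control of branch points near the boundary.

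*Proof.* Since $C$ is regular, it deforms to $J_k$-holomorphic curves. After pulling back by diffeomorphisms which preserve $L$ and tend to the identity, we may assume that $C$ is $J_k$-holomorphic for all $k$.

Extend $C$ slightly beyond its boundary. Use a metric for which $L$ is totally geodesic to identify a neighborhood of $C$ with a neighborhood of the zero section in $\pi:N\to C$. Then $L$ corresponds to $N_{\mathbb R}$. Let $w$ denote the fiber variable. Extend $N_{\mathbb R}$ over a collar of $\partial C$, so that $\operatorname{Im}w$ is defined there. On the collar choose a defining function $y$ of $\partial C$ which is positive and harmonic inside $C$.

**Step 1: the curves lie over $C$.** The function $y^2+|\operatorname{Im}w|^2$ has a non-degenerate minimum along the totally real submanifold $L$, so it is strictly plurisubharmonic near $\partial C$. For large $K$ the same holds for
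$$K\big(y^2+|\operatorname{Im}w|^2\big)-y ,$$
with respect to $J$ and to $J_k$ for large $k$. This function vanishes on $L$. For small fixed $\delta$ and large $k$, it is negative on $u_k$ where $y=\delta$. By the maximum principle, $y\ge0$ on $u_k$.

Let $\varepsilon_k=\max|w|$ on $u_k$. If $\varepsilon_k=0$, then $u_k$ covers $C$. We assume that $\varepsilon_k>0$ for all $k$ and derive a contradiction.

**Step 2: rescaling.** Divide $w$ by $\varepsilon_k$. We get curves $\tilde u_k$ in the unit disk bundle over $C$, holomorphic for structures $\tilde J_k$. These converge smoothly to a structure $J_N$ for which $\pi$ is holomorphic, and whose holomorphic graphs are the solutions of $D^Nw=0$ [DW21, Section 3].

Choose a Hermitian connection preserving $N_{\mathbb R}$ along $\partial C$. Let $\beta$ be the fiberwise Liouville form, which vanishes on $N_{\mathbb R}$, and let $\omega_C$ be an area form on $C$. Write $e^h$ and $e^v$ for the horizontal and vertical energy densities of $\tilde u_k$. Then, for a constant $c_1$,
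$$\begin{aligned}\tilde u_k^*\pi^*\omega_C&=e^h+o(1)(e^h+e^v),\\ \tilde u_k^*d\beta&\ge\tfrac12e^v-c_1|w|^2e^h-o(1)(e^h+e^v).\end{aligned}\tag{3}$$
So $K'\pi^*\omega_C+d\beta$ tames the $\tilde J_k$ uniformly when $K'$ is large, and $N_{\mathbb R}$ is Lagrangian for this form. By Stokes' theorem, $\int\tilde u_k^*d\beta=0$. The degree of $\pi\circ u_k$ is $\omega(u_k)/\omega(C)$, which is bounded. Hence the $\tilde u_k$ have bounded area.

By (R), a subsequence converges over $\operatorname{Int}C$ to a $J_N$-holomorphic curve $Z$. It is bounded, so none of its components lies in a fiber. Its normalization is therefore a finite branched cover of $\operatorname{Int}C$. The distinct local sheets $w_1,\dots,w_q$ of $Z$ solve $D^Nw_j=0$.

**Step 3: $Z$ is not the zero section.** Suppose that it is. Then $|w|\to0$ uniformly over compact subsets of $\operatorname{Int}C$. By (3) and the bound on the degree, the integral of $e^h$ over $\{y<\eta\}$ is $O(\eta)+o(1)$. Thus $\int|w|^2e^h\to0$. Integrating the second line of (3) gives $\int e^v\to0$.

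So the area of the part of $\tilde u_k$ where $|w|\ge\frac12$ tends to zero. But $\tilde u_k$ passes through a point with $|w|=1$. This contradicts monotonicity for curves with Lagrangian boundary [Sik94].

**Step 4: the boundary condition.** For $J_N$, the function $y$ is pluriharmonic. The Levi form of $y^2$ is positive in the horizontal direction. That of $|\operatorname{Im}w|^2$ is bounded below by a positive vertical form minus a bounded horizontal one. So, for small $c>0$, the function
$$y^2-y+c|\operatorname{Im}w|^2$$
is strictly plurisubharmonic on the unit disk bundle over the collar, for $J_N$ and hence for $\tilde J_k$. It vanishes on $N_{\mathbb R}$, and it is negative at $y=\delta$ if $c<\delta-\delta^2$. The maximum principle gives $c|\operatorname{Im}w|^2\le y$ on $\tilde u_k$, and therefore on $Z$.

**Step 5: $Z$ has finitely many branch points.** We use the following form of Schwarz reflection. Let $f$ be a bounded function on an open half-disk, with $\bar\partial f$ bounded and $\operatorname{Im}f\to0$ at the real axis. Then its reflection is locally of class $W^{1,p}$ on the full disk. To see this, subtract the Cauchy transform of the reflection of $\bar\partial f$ and apply the classical principle.

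Near a point of $\partial C$, trivialize $N$ so that $N_{\mathbb R}=\mathbb R^r$, and form the discriminant
$$\Theta=\prod_{j\ne l}(w_j-w_l)\in\operatorname{Sym}^{q(q-1)}\mathbb C^r .$$
It is single-valued, bounded and not identically zero. Its norm is comparable to $\prod|w_j-w_l|$. Since $|\bar\partial(w_j-w_l)|\lesssim|w_j-w_l|$, we have $|\bar\partial\Theta|\lesssim|\Theta|$. By Step 4, $\operatorname{Im}\Theta\to0$ at the real axis. So the reflection of $\Theta$ satisfies the same inequality on a full disk. By the Carleman similarity principle its zeros are isolated.

Every branch point is a zero of $\Theta$. Hence $Z$ is unbranched over a thin open collar of $\partial C$. Applying reflection to each sheet, we see that it extends to $\partial C$ with values in $N_{\mathbb R}$. The normalization of $Z$ thus compactifies to a finite union of covers of $C$. By Step 3, on one of them $w$ is a non-zero element of $\ker\varphi^*D^N$. This contradicts super-rigidity. ∎

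### 4.2. Proof of Theorem 3

Take $U=M$ in case (1) and $U=M\setminus W$ in case (2). On a small closed tubular neighborhood of $L$, the form $\omega$ has a primitive vanishing on $L$. So in case (2) every curve meets $U$.

**Structure of the curves.** All curves have index zero. For a simple curve, or a simple union of two curves, the expected dimensions are:

- $-2$ for an interior double point;
- $-1$ for an interior point on $L$;
- $-1$ for a boundary double point.

So for generic $J$ every simple curve is embedded and meets $L$ only along its boundary. Two such curves which share an open set coincide, by unique continuation, and otherwise they are disjoint. They are super-rigid by Theorem 1 and Remark 2.

The image of any curve is a finite union of images of simple curves [Per18, Theorem 3]. We conclude:

> $(**)$ Any connected finite union of images of $J$-holomorphic curves is a single simple curve, and this curve satisfies the hypotheses of Proposition 3.

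**Proof of (1).** Consider a sequence of simple curves with bounded area and with $\chi$ bounded below. By Gromov compactness [Liu02], a subsequence of their images converges to the image of a connected nodal curve. By $(**)$ this image is a single curve $C$. By Proposition 3 the subsequence is eventually equal to $C$. This proves finiteness, in both cases of the theorem.

**Proof of (2).** Let $\iota$ be the involution, and let $W'\subset W$ be an invariant open neighborhood of $L$. Let $J_k\to J$ in $\mathcal J$, and let $C_k$ be simple $J_k$-holomorphic curves of area at most $E$. Pass to a subsequence whose images converge to a compact connected set $K$.

By (R), $K\setminus L$ is a proper $J$-holomorphic curve in $M\setminus L$. In $W'$, the currents $C_k-\iota_*C_k$ have no boundary. Their tangent planes are complex for $J_k$ or for $-\iota_*J_k$, and both structures tend to $J$. So, by (R) again, $(K\cup\iota K)\cap W'$ is a proper $J$-holomorphic curve. In particular $K$ is the closure of $K\setminus L$.

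The involution lifts to the normalization $\hat Z$ of this doubled curve. The preimage of $L$ in $\hat Z$ is compact. It consists of the fixed circles of the lift and of finitely many points over singular points. Near $L$, the normalization of $K\setminus L$ is a union of components of the complement of this preimage. Add the finitely many points, and add one copy of each fixed circle for each side of it that occurs. We obtain a compact bordered Riemann surface with a $J$-holomorphic map onto $K$, which sends the boundary to $L$.

By $(**)$, $K$ is a single simple curve. By Proposition 3, $C_k$ is its $J_k$-holomorphic deformation for large $k$. Taking $J_k=J$ shows that there are finitely many simple $J$-holomorphic curves of area at most $E$. For general $J_k$, the argument shows that every simple curve of area at most $E$ for a nearby structure is the deformation of one of these. ∎

### 4.3. What remains open

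We do not prove that, for generic $J$ in all of $\mathcal J$, an area bound alone leaves finitely many simple curves. Theorem 3 gives this only near generic symmetric structures. For closed curves, Zhang [Zha26] has shown that area bounds genus for every $J$. In the bordered case symmetry enters our argument once, to show that the limit $K$ has finite topology along $L$. By Proposition 3, this regularity statement is the only missing step.
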